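# Self-avoiding walks counted by length and endpoint are not D-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W(x,y;t)$ be the generating function of self-avoiding walks on the square lattice, counted by their length and by the coordinates of their endpoint. We prove that it is not D-finite. The same holds for self-avoiding walks in the quarter plane, and on $\mathbb Z^d$ for every $d\ge2$.

The obstruction is a curve of poles of $W$, which we show to be transcendental. In a suitable limit, this curve is described by signed walks with small steps that bounce between the two axes of a quadrant. We study these walks with an orbit sum and the kernel method, and find a logarithmic singularity. The nature of the series that records the length alone remains open.

## 1. Introduction

A basic question about a family of lattice walks is whether its generating function, by length and endpoint, is D-finite. Bousquet-Mélou and Mishna [7] reduced the case of small steps in the quarter plane to 79 models, attached a group to each, and conjectured that the series is D-finite exactly when this group is finite. This is now a theorem [7, 4, 21, 23, 22, 5]. The classification has since been refined to non-linear differential equations [2, 9], and current work addresses higher dimensions [10] and interacting boundaries [3].

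The best-known constraint on a walk, however, is self-avoidance. Self-avoiding walks have long been expected to have a non-D-finite generating function, but no functional equation comparable to those of [7] is available for them. The closest results we know are of three kinds.

- **Anisotropic polygons.** Guttmann and Enting [17] proposed to test solvability by giving different weights to horizontal and vertical steps. Rechnitzer [24] proved that the resulting series of self-avoiding polygons is not D-finite. His argument needs the two weights to be independent.
- **Solvable subclasses.** Some families of prudent walks [6] and of weakly directed walks [1] have been counted exactly, and their series are not D-finite. This does not determine the nature of the full series.
- **Renewal theory.** Building on Kesten's irreducible bridges [20], Chayes and Chayes [8] and Ioffe [18] described the dominant pole of the series of all self-avoiding walks below the critical point. They obtained analyticity results, which do not exclude D-finiteness.

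To our knowledge, non-D-finiteness has not been proved before for unrestricted self-avoiding walks in which all steps have the same weight.

### 1.1. Results

Fix $d\ge2$, and let
$$W(x,y;t)=\sum_w t^{n}x^ay^b .$$
The sum runs over self-avoiding walks $w$ on $\mathbb Z^d$ that start at the origin, $n$ is the length of $w$, and $a,b$ are the first two coordinates of its endpoint. Let $W^+(x,y;t)$ be the corresponding series for self-avoiding walks in the quadrant $\mathbb N^2$.

**Theorem 1.** *The series $W$ and $W^+$ are not D-finite. More precisely, neither is annihilated by a non-zero operator $\sum_i p_i\,(x\partial_x+y\partial_y)^i$ with coefficients $p_i\in\mathbb C((t))[x,y]$.*

The series that records all $d$ coordinates is therefore not D-finite either: an operator of this form could be specialized one extra variable at a time, after removing common factors from its coefficients.

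The proof also has a geometric consequence. For $d=2$ and $t>0$, let $\mathcal D_t$ be the set of positive $(x,y)$ at which $W$ converges. In logarithmic coordinates, this is the *Wulff shape* of the model. For the simple random walk, the corresponding boundary is the algebraic curve $t(x+1/x+y+1/y)=1$.

**Theorem 2.** *There exists $t_0>0$ such that, for all but countably many $t\in(0,t_0)$, the boundary of $\mathcal D_t$ is not contained in an algebraic curve.*

Theorem 1 does not imply that the length series $W(1,1;t)$ is not D-finite. We do not settle that question.

### 1.2. Comments and outline of the paper

In Section 2 we apply Kesten's decomposition [20] along the diagonal direction. It exhibits a curve of poles, which must be algebraic if the series is D-finite. We then follow this curve to infinity, where the weights of E and N steps become opposite. In this limit only walks that cross each diagonal line three times survive. Their signed generating function $\beta(\rho)$ would have to be algebraic.

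In Section 3 we encode these walks by triples of directed paths, and hence by quadrant walks with steps N, S, E, W, SE and NW. This step set is solved in [7, Section 5.2], and we use the orbit sum of that paper, which here is a form of the reflection principle [16]. Self-avoidance adds an interaction with the axes.

In Section 4 we prove that $\beta$ is transcendental. At the critical point, we turn the kernel equation into a boundary value problem, as in [11]. This gives enough control of the interaction to show that the third derivative of $1/\beta$ diverges logarithmically. The use of a logarithm to prove transcendence is classical [12].

### 1.3. Preliminaries and notation

A series is *D-finite* if its partial derivatives span a finite-dimensional space over the field of rational functions. It is then annihilated by an operator as in Theorem 1.

The *level* of a vertex with first coordinates $a,b$ is $a+b$. Steps E and N are *forward*, steps W and S are *backward*, and any other step is *neutral*. A walk of length $n$ ending at level $h$ has *excess* $m=n-h$. This is twice its number of backward steps, plus its number of neutral steps. We set
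$$x=s/t,\qquad y=su/t,\qquad \sigma=s(1+u).$$
A walk then has weight $s^hu^bt^m$, the two forward steps have total weight $\sigma$, and $x\partial_x+y\partial_y=s\partial_s$.

A bar denotes complex conjugation, and $\omega=e^{2\pi i/3}$. We use the formulas of Weyl and Pieri for the characters of $SU(3)$; see [15]. We also use the analytic Fredholm theorem [25, Theorem VI.14]: if $L(\rho)$ is a holomorphic family of compact operators on a disc, and $1-L(0)$ is invertible, then $(1-L(\rho))^{-1}$ is meromorphic on the disc.

## 2. The curve of poles

### 2.1. Cut steps

A *cut step* of a walk is a step from some level $k$ to level $k+1$ such that all earlier vertices have level at most $k$, and all later ones have level at least $k+1$. A self-avoiding walk without cut steps is a *piece*.

If a piece ends at level $h>0$, it crosses backward each of the $h$ gaps between levels $0$ and $h$. Every piece therefore satisfies
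$$2h\le m,\qquad n\le 3m/2. \tag{1}$$
In particular, there are finitely many pieces of each excess.

Let $C$ count all pieces, $A$ those that end at their highest level, $A'$ those that start at their lowest level, and $B$ those with both properties. These four series belong to $\mathbb Q[s^{\pm1},u^{\pm1}][[t]]$ and equal $1+O(t)$. Put
$$\mathcal R=\mathbb C\Big[s^{\pm1},u^{\pm1},\frac1{1-s},\frac1{1-su}\Big].$$

**Lemma 3.** *Each of $W$ and $W^+$ can be written as*
$$N_1+\frac{N_2}{1-\sigma B},\qquad N_1,N_2\in\mathcal R[[t]],\quad N_2=\sigma+O(t).$$

*Proof.* Deleting the cut steps of a walk leaves a sequence of pieces that occupy disjoint sets of levels. They can be chosen independently, so
$$W=C+\frac{\sigma AA'}{1-\sigma B}. \tag{2}$$

In the quadrant, let $F$ count the walks that end at their highest level. Let $A^+$ and $C^+$ be the parts of $A$ and $C$ formed of quadrant walks. Removing the last cut step and the last piece gives
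$$F=A^++\sigma BF-E_1,\qquad W^+=C^++\sigma A'F-E_2 .$$
Here $E_1$ and $E_2$ count the concatenations of a walk counted by $F$, a forward step and a piece that leave the quadrant. Both are $O(t)$, and it suffices to show that they lie in $\mathcal R[[t]]$.

Fix the excess $m$ of such a concatenation. Its last piece starts in the quadrant and leaves it within $3m/2$ steps. Hence the whole walk has at most $4m$ steps E, or at most $4m$ steps N.

A walk of the first kind consists of a bounded number of non-empty pieces and E cut steps, separated by runs of N cut steps. After a run of length $m$, the ordinate can no longer become negative. Whether the walk is counted thus depends on each run length only through its minimum with $m$. These walks therefore contribute a Laurent polynomial divided by a power of $1-su$. The second kind is symmetric and gives powers of $1-s$. Finitely many walks are of both kinds. ∎

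The equation $\sigma B=1$ has a unique solution $s=\mu(u;t)$ in $\mathbb Q(u)[[t]]$ with $\mu=1/(1+u)+O(t)$.

**Proposition 4.** *If $W$ or $W^+$ is annihilated by an operator as in Theorem 1, then $\mu$ is algebraic over $\mathbb C((t))(u)$.*

*Proof.* Write the operator as $\sum_{i\le r}p_i\partial_s^i$, with $p_i\in\mathbb C[[t]][s,u]$ and $p_r\neq0$. Let $D=1-\sigma B$. The differential equation holds in $\mathcal R[1/(1-\sigma)][[t]]$, because expansion in powers of $s$ is injective on this ring. Multiplying it by $D^{r+1}$ gives
$$p_r\,N_2\,(\partial_sD)^r\in D\,\mathcal R[[t]].$$
No element of $\mathcal R$ has a pole along $s=1/(1+u)$, so we may substitute $s=\mu$. Then $D$ vanishes, while $N_2=1+O(t)$ and $\partial_sD=-(1+u)+O(t)$. Hence $p_r(\mu,u;t)=0$. ∎

### 2.2. Following the curve to infinity

By (1), we can write $B=\tilde B(st^2,u;t)$ with $\tilde B(\rho,u;t)\in\mathbb Q[u^{\pm1}][[\rho,t]]$. Define
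$$\beta(\rho)=\tilde B(\rho,-1;0).$$
This series counts, with weight $\rho^h(-1)^b$, the pieces of $B$ whose excess is exactly $2h$. We call them *blocks*. A block has no neutral step, stays between levels $0$ and $h$, and crosses each intermediate gap exactly three times. In particular, $\beta$ does not depend on $d$.

**Proposition 5.** *If $\mu$ is algebraic over $\mathbb C((t))(u)$, then $\beta$ is algebraic over $\mathbb C(\rho)$.*

*Proof.* Let $\Phi(z,u;t)\in\mathbb Q[u^{\pm1}][[z,t]]$ be the compositional inverse of $\rho\mapsto\rho\tilde B(\rho,u;t)$. The equation $\sigma B=1$ says that
$$t^2\mu=\Phi\big(t^2/(1+u),u;t\big).$$
Choose a non-zero $P\in\mathbb C[[t]][\rho,u]$ with $P(t^2\mu,u;t)=0$.

Reduce the series $P(\Phi,u;t)$ modulo $t^2-(1+u)z$. The remainder has the form $P_0(z,u)+tP_1(z,u)$, with $P_0,P_1\in\mathbb C[u^{\pm1}][[z]]$. It vanishes at $z=t^2/(1+u)$, so $P_0=P_1=0$ by parity in $t$. Thus $P(\Phi,u;t)$ is a multiple of $t^2-(1+u)z$.

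Taylor expansion at $u=-1$ makes the substitution $u=-1+t^2/z$ a ring homomorphism into $\mathbb C((z))[[t]]$. We obtain
$$P\big(\Phi(z,-1+t^2/z;t),\,-1+t^2/z;\,t\big)=0.$$
Let $P^*(\rho,\zeta)$ be the first non-zero coefficient, in $t$, of $P(\rho,-1+t^2\zeta;t)$. It is a polynomial, and $P^*(\Phi(z,-1;0),1/z)=0$. Setting $z=\rho\beta(\rho)$ proves the claim. ∎

Sections 3 and 4 are devoted to the following result. Together with Propositions 4 and 5, it proves Theorem 1.

**Proposition 6.** *The series $\beta$ is transcendental.*

*Proof of Theorem 2, assuming Proposition 6.* By (1), the number of pieces grows at most exponentially with the excess. Hence $A,A',B,C$ converge near $(s,u,t)=(1/2,1,0)$, and $\mu$ is analytic near $(u,t)=(1,0)$. For positive arguments in this neighbourhood, (2) shows that $W$ converges exactly when $\sigma B<1$. For small $t$, the boundary of $\mathcal D_t$ therefore contains an arc $s=\mu(u;t)$.

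Suppose that this arc is algebraic for uncountably many $t$. Then some fixed finite family of monomials $\mu^au^b$ is linearly dependent, as functions of $u$, for uncountably many $t$. Its Wronskian in $u$ is analytic in $t$, and hence vanishes identically. The family is thus linearly dependent over $\mathbb C((t))$, the field of constants of $\partial_u$. This contradicts Propositions 5 and 6. ∎

## 3. From blocks to quadrant walks

### 3.1. Zigzags

A vertex of a block is a *peak* if its two neighbours on the walk lie one level lower. It is a *valley* if they both lie one level higher. Counting edges in a non-empty block shows that:

- level $0$ contains the starting point and one valley;
- level $h$ contains the endpoint and one peak;
- any other level contains either three vertices through which the walk passes monotonically, or one such vertex, one peak and one valley.

A non-empty block with no level of the last kind is a *zigzag*. Splitting at the monotone vertex of each such level writes a block uniquely as a concatenation of zigzags. Conversely, a concatenation of zigzags is a block unless the peak of one of them coincides with the valley of the next.

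A zigzag is the union of three paths with steps N and E. They go from the starting point to the peak, from the valley to the peak, and from the valley to the endpoint. They meet only at the peak and the valley, so they cannot cross, and the second lies between the other two.

The zigzag is *positive* if its valley has ordinate $k\ge1$. The ordinate of its endpoint then exceeds that of its peak by some $l\ge1$, and we call $(k,l)$ its *type*. *Negative* zigzags are the mirror images of positive ones in the main diagonal, with the same type.

Let $K_{kl}(\rho)$ count positive zigzags of type $(k,l)$ with weight $\rho^h(-1)^b$. This series is $O(\rho^{\max(k,l)})$. A half-turn shows that the matrix $K=(K_{kl})_{k,l\ge1}$ is symmetric. Reflection replaces $b$ by $h-b$, so negative zigzags are counted by $K(-\rho)$. Let $e=(1,0,0,\dots)^T$.

**Lemma 7.** *Let $v(\rho)$ be the vector of power series defined by $v(\rho)=e+K(\rho)\,v(-\rho)$. Then*
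$$\frac1{\beta(\rho)}=1-\rho^2\big(v_1(\rho)+v_1(-\rho)\big).$$

*Proof.* Consecutive zigzags of types $(k,l)$ and $(k',l')$ collide exactly when they have opposite signs and $l=k'$. Write $K_\pm=K(\pm\rho)$, and let $\mathbf 1$ be the all-ones vector. Inclusion–exclusion over collisions gives $1/\beta=1-J$, with
$$J=\sum_{j\ge1}(-1)^{j-1}\,\mathbf 1^T\big(K_+K_-K_+\cdots+K_-K_+K_-\cdots\big)\mathbf 1,$$
where each product has $j$ factors.

In a positive zigzag with $h\ge2$, the last step of the third path can be switched between N and E. This preserves $k$ and $h$ and reverses the sign of the weight. The only positive zigzag with $h=1$ is N-W-N, of type $(1,1)$ and weight $\rho$. Hence $K_\pm\mathbf 1=\pm\rho e$.

The two terms with $j=1$ cancel. For $j\ge2$, the sign $(-1)^{j-1}$ and the two outer factors together give $\rho^2$. What remains is the $(1,1)$ entry of an alternating product of $j-2$ factors. Since $v=e+K_+e+K_+K_-e+\cdots$, the result follows. ∎

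### 3.2. A functional equation and its orbit sum

Let $b_1,b_2,b_3$ be the ordinates, at a given level, of the three paths of a positive zigzag. As the level increases, the point $(b_2-b_1,b_3-b_2)$ moves from $(k,0)$ to $(0,l)$ through points with positive coordinates. The sign $(-1)^b$ is obtained by giving weight $-1$ to each N step of each path. The step polynomial of this quadrant walk is therefore
$$S(X,Y)=\Big(1-\frac1X\Big)\Big(1-\frac XY\Big)(1-Y)=X+\frac1Y+\frac YX-\frac1X-Y-\frac XY .$$

Let $Q_k(X,Y)$ count the non-empty walks from $(k,0)$ all of whose later vertices have positive coordinates, with $\rho$ marking the length. Adding one step at a time gives
$$(1-\rho S)\,Q_k(X,Y)=\rho(1-X)X^{k-1}Y-F_k(Y)-G_k(X). \tag{3}$$
Here $F_k(Y)=\sum_lK_{kl}Y^l$ counts walks stopped on the vertical axis, and $G_k(X)$ those stopped on the horizontal axis.

Put $(z_1,z_2,z_3)=(1/X,X/Y,Y)$. Then $z_1z_2z_3=1$ and $S=\prod_j(1-z_j)$, and the group of the walk permutes the $z_j$. We regard the $z_j$ as the eigenvalues of a matrix $g\in SU(3)$, so that
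$$S=\det(1-g)=-2i\operatorname{Im}\operatorname{tr}g .$$
Let $h_k(g)$ be the character of the $k$th symmetric power, with $h_{-1}=0$, and put $\varphi_k=\overline{h_{k-1}}-\overline{h_{k-2}}$. All integrals over $SU(3)$ use the Haar probability measure.

**Proposition 8.** *We have*
$$K_{kl}(\rho)=\rho\,\mathbb 1_{k=l=1}+\rho^2\int_{SU(3)}\frac{\varphi_k(g)\varphi_l(g)}{1-\rho S(g)}\,dg. \tag{4}$$

*Proof.* Take the alternating sum of (3) over the six permutations of the $z_j$. The terms $F_k$ and $G_k$ disappear.

For $a,b\ge1$, the alternating sum of $X^aY^b$, divided by that of $XY$, is the irreducible character $\psi_{ab}$ with highest weight $(a+b-2,a-1,0)$. In particular, $\psi_{1b}=h_{b-1}$ and $\psi_{a1}=\overline{h_{a-1}}$. Writing $Q_k=\sum q_{ab}X^aY^b$, we get $\sum q_{ab}\psi_{ab}=-\rho\varphi_k/(1-\rho S)$. By orthogonality,
$$q_{ab}=-\rho\int\frac{\varphi_k\,\overline{\psi_{ab}}}{1-\rho S}\,dg. \tag{5}$$
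Finally, considering the last step gives $K_{kl}=\rho\mathbb 1_{k=l=1}+\rho(q_{1,l-1}-q_{1,l})$, with $q_{1,0}=0$. ∎

## 4. The series β is transcendental

We study $\beta$ along the imaginary axis, and write
$$\rho=ir,\qquad r_c=\frac1{3\sqrt3},\qquad \varepsilon=r_c-r .$$
Derivatives of $K$ are taken with respect to $r$. The letter $C$ now denotes constants independent of $k$, $l$ and $r$.

### 4.1. Estimates on the matrix K

**Lemma 9.** *The matrix $K(\rho)$ is a holomorphic family of Hilbert–Schmidt operators on $\ell^2$ for $|\rho|<r_c$. Along $\rho=ir$, its entries extend continuously to $r=r_c$, and*
$$|K^{(j)}_{kl}|\le C\,k^2l^2\,(k+l)^{2j-6}\qquad(j=0,1,2;\ \ 0\le r<r_c). \tag{6}$$
*As $r\to r_c$, the ratio $K'''_{kl}/\log(1/\varepsilon)$ is bounded by $Ck^2l^2$. It tends to $-c_0\varphi_k(\omega I)\varphi_l(\omega I)$, where $c_0>0$ is a constant.*

*Proof.* If $g$ has eigenvalues $e^{i\theta_j}$, then $|S|=8\prod_j|\sin(\theta_j/2)|$. This is at most $3\sqrt3$, with equality only at $\omega I$ and $\bar\omega I$. The maximum of $\operatorname{Im}\operatorname{tr}g$ is attained at $\omega I$, and is non-degenerate.

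Let $\delta(g)$ be the distance from $g$ to $\omega I$. Then
$$D:=1-\rho S=1-2r\operatorname{Im}\operatorname{tr}g\asymp\varepsilon+\delta^2,\qquad |\nabla D|\le C\delta .$$
Hence the function $f=\partial_r^j(r^2/D)$ satisfies $|\nabla^pf|\le C\delta^{-2j-2-p}$ for each fixed $p$. As $SU(3)$ has dimension 8, this function is integrable for $j\le2$, uniformly in $r$. Dominated convergence gives continuity at $r_c$, and (6) is clear when $N=k+l$ is bounded.

By Pieri's rule, $\varphi_k\varphi_l$ is a signed sum of irreducible characters whose dimensions add up to at most $k^2l^2$. Each is the conjugate of a character indexed by a partition of size at least $N-4$ with at most two parts. For large $N$, each is therefore an eigenfunction of the Laplacian with eigenvalue of order $N^2$.

Let $\psi$ be one of these characters, so that $|\psi|\le\dim\psi$. Split $f$ with a smooth cutoff at $\delta\approx1/N$. Bound the inner part directly, and move four powers of the Laplacian onto the outer part. This gives
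$$\Big|\int f\psi\Big|\le C\dim\psi\Big(\int_{\delta<2/N}\delta^{-2j-2}+N^{-8}\int_{\delta>1/N}\delta^{-2j-10}\Big)\le C\dim\psi\;N^{2j-6}.$$
Summing over $\psi$ proves (6).

For complex $\rho$ with $|\rho|<r_c$, the function $1/(1-\rho S)$ is smooth. The same integration by parts then gives decay faster than any power of $N$, locally uniformly in $\rho$. This proves the first assertion.

Finally,
$$K'''_{kl}=-6r^2\int\varphi_k\varphi_l\,(2\operatorname{Im}\operatorname{tr}g)^3D^{-4}\,dg+O(k^2l^2).$$
Since the maximum is non-degenerate and the dimension is 8, the measure $D^{-4}dg/\log(1/\varepsilon)$ converges to a positive multiple of the point mass at $\omega I$. This gives the last two assertions. ∎

The series $K_{kl}$ have real coefficients, so $K(-ir)=\overline{K(ir)}$. Define a real-linear operator $T=T(r)$ on $\ell^2$ by
$$Tw=K(ir)\,\bar w .$$
It is self-adjoint for the real inner product $(w,w')=\operatorname{Re}\sum_k w_k\overline{w'_k}$. By (6), it is compact and depends norm-continuously on $r\in[0,r_c]$. The equation of Lemma 7 becomes $v=e+Tv$.

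**Lemma 10.** *Let $\gamma\in\{2,4\}$ and $w\in\ell^2$. If $|(w-Tw)_k|\le k^{-\gamma}$ for all $k$, then $|w_k|\le C(1+\|w\|_2)\,k^{-\gamma}$.*

*Proof.* By (6), a bound $w_k=O(k^{-a})$ implies $(Tw)_k=O(k^{-a-1})$ if $0\le a<3$, and $(Tw)_k=O(k^{-4})$ if $a>3$. Apply this successively with $a=0,1,2,5/2,7/2$, stopping when the exponent $\gamma$ is reached. ∎

### 4.2. The roots of the kernel at the critical point

In this subsection and the next, $r=r_c$. Thus
$$\rho=\frac{i}{3\sqrt3}=\frac1{(1-\omega)^3}.$$
The curve $1-\rho S=0$ is now rational. To parametrize it, put
$$\eta_0=3\sqrt3+i,\qquad p(\eta)=\eta^3-24\eta,\qquad z(\eta)=\omega\,\frac{\eta-\eta_0}{\eta+\bar\eta_0}.$$
The map $z$ sends the right half-plane onto the unit disc, and $z(\infty)=\omega$. Direct calculation gives
$$1-z(\eta)=(1-\omega)\frac{\eta+2i}{\eta+\bar\eta_0},\qquad p(\eta)-56i=(\eta+2i)(\eta-\eta_0)(\eta+\bar\eta_0). \tag{7}$$
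It follows that, if $\eta_1,\eta_2,\eta_3$ are the roots of $p(\eta)=\text{constant}$, then $\prod z(\eta_j)=1$ and $\prod(1-z(\eta_j))=1/\rho$.

For real $\xi\ge\sqrt{32}$, we use the three roots
$$-\xi\qquad\text{and}\qquad\eta_\pm=\tfrac12\Big(\xi\pm i\sqrt{3(\xi^2-32)}\Big).$$
Put $z_\pm=z(\eta_\pm)$ and $X=1/z(-\xi)=\overline{z(\xi)}$. These three points are non-zero and lie in the open unit disc. The kernel vanishes at both $(X,z_+)$ and $(X,z_-)$.

By (5), the coefficients $q_{ab}$ extend continuously to $r_c$ and grow at most polynomially in $a$ and $b$. Hence (3) holds at $r_c$ for $0<|X|,|Y|<1$. Substituting the two roots and subtracting gives
$$F_k(z_+)-F_k(z_-)=\rho\,(z_+-z_-)(1-X)X^{k-1}.$$

For $w\in\ell^1$, write $P_w(Y)=\sum_kw_kY^k$. By (6), $Tw$ is again in $\ell^1$. Multiplying the last identity by $\bar w_k$ and summing, we obtain
$$P_{Tw}(z_+)-P_{Tw}(z_-)=\rho\,(z_+-z_-)\,\frac{1-X}{X}\;\overline{P_w(z(\xi))}. \tag{8}$$
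We define a norm on $\ell^1$ by
$$\|w\|_*=\sup_{\xi\ge\sqrt{32}}|P_w(z(\xi))|.$$

**Lemma 11.** *For all $w\in\ell^1$, we have $\|Tw\|_*\le0.68\,\|w\|_*$. Moreover, $\|Te\|_*\le0.27$.*

*Proof.* The points $\eta_\pm$ describe a branch of a hyperbola. Let $\Omega$ be the region to its right, which contains $\eta_0$ and the ray $[\sqrt{32},\infty)$. The polynomial $p$ maps $\Omega$ conformally onto $\mathbb C\setminus(-\infty,-32\sqrt2]$. Indeed, if $\eta=4\sqrt2\cosh\zeta$, then $p(\eta)=32\sqrt2\cosh3\zeta$, and $\Omega$ corresponds to $|\operatorname{Im}\zeta|<\pi/3$.

Define $\Psi$ on the slit plane by $\Psi(p(\eta))=P_{Tw}(z(\eta))$. This function is holomorphic and bounded, and it vanishes at $p(\eta_0)=56i$. Its jump across the slit at the point $-p(\xi)$ is given by (8). Since $\rho(1-1/X)(1-z_+)(1-z_-)=1$, the factor in front of $\overline{P_w(z(\xi))}$ in (8) has modulus
$$\kappa(\xi)=\Big|\frac1{1-z_+}-\frac1{1-z_-}\Big|=\frac{6\sqrt{\xi^2-32}}{|\xi^2-28+2i\xi|}.$$

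For real $\lambda\ge32\sqrt2$, Cauchy's formula for $\Psi(\lambda)-\Psi(56i)$ yields
$$|\Psi(\lambda)|\le\frac1{2\pi}\int_{\sqrt{32}}^\infty\kappa(\xi)\,|P_w(z(\xi))|\,\frac{|\lambda-56i|}{\lambda+p(\xi)}\,\frac{p'(\xi)\,d\xi}{|p(\xi)+56i|}.$$
Both $\lambda$ and $p(\xi)$ are at least $32\sqrt2$, so $|\lambda-56i|\le\lambda+p(\xi)$. Therefore
$$\|Tw\|_*\le\frac1{2\pi}\int_{\sqrt{32}}^\infty|P_w(z(\xi))|\,\frac{\kappa(\xi)\,p'(\xi)}{|p(\xi)+56i|}\,d\xi. \tag{9}$$

For the first bound, use (7) and put $\tau=\xi^2-32$. The ratio $\|Tw\|_*/\|w\|_*$ is at most
$$\frac9{2\pi}\int_0^\infty\frac{\sqrt\tau\,(\tau+24)\,d\tau}{(\tau^2+12\tau+144)\sqrt{(\tau+32)(\tau+36)}}\le\frac9{2\pi}\int_0^\infty\frac{\sqrt\tau}{\tau^2+12\tau+144}\Big(1-\frac8{\tau+32}\Big)d\tau .$$
By residues,
$$\int_0^\infty\frac{\sqrt\tau\,d\tau}{\tau^2+12\tau+144}=\frac\pi6,\qquad\int_0^\infty\frac{\sqrt\tau\,d\tau}{(\tau^2+12\tau+144)(\tau+32)}=\frac{\pi}{6(44+24\sqrt2)}.$$
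Since $44+24\sqrt2<78$, the ratio is less than $\frac34(1-\frac8{78})<0.68$.

For the second bound, we have $P_e(z)=z$ and
$$\kappa(\xi)\,|z(\xi)|=\frac{6\sqrt{\xi^2-32}}{(\xi+\sqrt{27})^2+1}.$$
Also, the identity $(\xi^2-32)(\xi^2-8)^2=p(\xi)^2-2048$ shows that $\sqrt{\xi^2-32}\;p'(\xi)\le3p(\xi)$. Thus (9) gives
$$\|Te\|_*\le\frac9\pi\int_{\sqrt{32}}^\infty\frac{d\xi}{(\xi+\sqrt{27})^2}=\frac9{\pi(\sqrt{32}+\sqrt{27})}<0.27. \qquad ∎$$

### 4.3. A non-vanishing amplitude

**Proposition 12.** *At $r=r_c$, the operator $1-T$ is invertible on $\ell^2$. The vector $v=(1-T)^{-1}e$ satisfies $v_k=O(k^{-4})$, and the number*
$$\alpha=\sum_{k\ge1}v_k\,\overline{\varphi_k(\omega I)}$$
*satisfies $\operatorname{Re}(\alpha^2)>0$.*

*Proof.* If $w=Tw$, then $w\in\ell^1$ by Lemma 10, and so $w=0$ by Lemma 11. As $T$ is compact, $1-T$ is invertible. Lemma 10 gives the decay of $v$. In particular, $P_v$ is twice continuously differentiable on the closed unit disc.

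Define
$$M_0=\sum_k v_k\omega^{k-1},\qquad M_1=\sum_k k\,v_k\omega^{k-1},\qquad M_2=\sum_k\binom k2v_k\omega^{k-1}.$$
Since $\overline{\varphi_k(\omega I)}=\binom{k+1}2\omega^{k-1}-\binom k2\omega^{k-2}$, we have
$$\alpha=M_1+(1-\bar\omega)M_2 .$$

We first express $\alpha$ in terms of $M_0$ alone. As $v=e+Tv$, equation (8) reads
$$\frac{P_v(z_+)-P_v(z_-)}{z_+-z_-}=1+\rho\sum_k\bar v_k\,(X^{k-1}-X^k).$$
Let $\xi\to\infty$, and put $\nu=6\sqrt3/\xi$. Then
$$z_\pm=\omega+O(\nu),\qquad z_++z_-=2\omega-\omega\nu+O(\nu^2),\qquad X=\bar\omega(1-\nu)+O(\nu^2).$$
The left-hand side is therefore $M_1-M_2\nu+o(\nu)$. Comparing the terms of order $1$ and $\nu$ gives
$$M_1=1+\rho(1-\bar\omega)\overline{M_0},\qquad M_2=\rho\big((1-\bar\omega)\overline{M_1}-\overline{M_0}\big).$$
Now $\rho(1-\bar\omega)=\omega/3$. Hence
$$\alpha=1+\frac{\omega-1}3\,\overline{M_1}=\frac{1-\bar\omega}9\,(3+M_0). \tag{10}$$

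It remains to locate $M_0$. Lemma 11, applied to $v-e=Te+T(v-e)$, gives
$$\|v-e\|_*\le\frac{0.27}{1-0.68}<1 .$$
Letting $\xi\to\infty$ in the definition of this norm, we get $|M_0-1|<1$. Consequently,
$$|\arg(3+M_0)|<\arcsin(1/4)<\pi/12 .$$
Since $\arg(1-\bar\omega)=\pi/6$, equation (10) shows that $\alpha\ne0$ and $\pi/12<\arg\alpha<\pi/4$. ∎

### 4.4. A logarithmic singularity

*Proof of Proposition 6.* By Lemma 9 and the analytic Fredholm theorem, the vector
$$v(\rho)=\big(1-K(\rho)K(-\rho)\big)^{-1}\big(e+K(\rho)e\big)$$
is meromorphic in $|\rho|<r_c$. By Lemma 7, so is $1/\beta$.

For $r$ close to $r_c$, the operator $1-T$ has a uniformly bounded inverse, by Proposition 12 and norm continuity. So does $1+T$, because $T(iw)=-iTw$. As $K(ir)K(-ir)=T^2$, the continuation of $v$ to these points is $v=(1-T)^{-1}e$, and
$$\frac1{\beta(ir)}=1+2r^2H(r),\qquad H(r)=(e,v).$$

Primes now denote derivatives in $r$. Using the self-adjointness of $T$ and the identity $v'=(1-T)^{-1}T'v$, we find
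$$H'=(v,T'v),\qquad H''=(v,T''v)+2(v',T'v),$$
$$H'''=(v,T'''v)+6\,(v',T''v)+6\,(v',T'v'). \tag{11}$$

The following bounds are uniform as $r\to r_c$. Lemma 10 gives $v_k=O(k^{-4})$. By (6), it follows that $(T'v)_k=O(k^{-2})$ and $(T''v)_k=O(1)$. Lemma 10, applied to $v'-Tv'=T'v$, then gives $v'_k=O(k^{-2})$. The last two terms of (11) are thus bounded by constant multiples of $\sum_k k^{-2}$ and $\sum_{k,l}(k+l)^{-4}$, which are finite.

The first term of (11) is $\operatorname{Re}\sum_{k,l}K'''_{kl}\,\bar v_k\bar v_l$. The vector $v$ is continuous at $r_c$. Hence Lemma 9 and dominated convergence give
$$\lim_{r\to r_c}\frac{H'''(r)}{\log(1/\varepsilon)}=-c_0\operatorname{Re}(\bar\alpha^2),$$
and this limit is non-zero by Proposition 12.

If $\beta$ were algebraic, then $H'''$ would be algebraic too, and would have a Puiseux expansion at $r_c$. It could not be equivalent to a non-zero multiple of $\log(1/\varepsilon)$. ∎

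This completes the proofs of Theorems 1 and 2.

## 5. Final comments and questions

### 5.1. Fewer variables

Is $W(1,1;t)$ D-finite? Our argument needs both endpoint variables, since it follows the curve of poles to a region where $y/x$ is close to $-1$. A natural intermediate case is $W(x,1;t)$, which counts self-avoiding walks pulled by a force along one axis.

### 5.2. Other step sets

One may ask for a self-avoiding version of the classification in [7]: for which sets of small steps is the series of self-avoiding walks D-finite? Directed and partially directed walks give rational series. For other step sets, one can try to degenerate the curve of poles along an edge of the convex hull of the steps. The triangular and king lattices are the first cases to examine.

### 5.3. Differentially algebraic series

Nine of the 56 non-D-finite quadrant models satisfy non-linear differential equations [2]. Such equations allow transcendental curves of poles, so Proposition 4 does not rule them out for $W$. We expect that $W$ satisfies none.

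### 5.4. Exceptional fugacities

Theorem 2 leaves a countable set of small values of $t$ undecided. Is the boundary of $\mathcal D_t$ transcendental for every subcritical $t>0$? Near $t=0$, a uniform version of the estimates of Section 4 may give an answer. For general background on the subcritical regime, see [19].

## References

1. A. Bacher and M. Bousquet-Mélou, Weakly directed self-avoiding walks, *J. Combin. Theory Ser. A* 118 (2011).
2. O. Bernardi, M. Bousquet-Mélou and K. Raschel, Counting quadrant walks via Tutte's invariant method, *Combin. Theory* 1 (2021).
3. P. Bonnet, Walks in the quadrant with interacting boundaries: genus zero case, arXiv:2603.07827.
4. A. Bostan and M. Kauers, The complete generating function for Gessel walks is algebraic, *Proc. Amer. Math. Soc.* 138 (2010).
5. A. Bostan, K. Raschel and B. Salvy, Non-D-finite excursions in the quarter plane, *J. Combin. Theory Ser. A* 121 (2014).
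6. M. Bousquet-Mélou, Families of prudent self-avoiding walks, *J. Combin. Theory Ser. A* 117 (2010).
7. M. Bousquet-Mélou and M. Mishna, Walks with small steps in the quarter plane, *Contemp. Math.* 520 (2010); arXiv:0810.4387.
8. J. T. Chayes and L. Chayes, Ornstein–Zernike behavior for self-avoiding walks at all noncritical temperatures, *Comm. Math. Phys.* 105 (1986).
9. T. Dreyfus, C. Hardouin, J. Roques and M. F. Singer, On the nature of the generating series of walks in the quarter plane, *Invent. Math.* 213 (2018).
10. A. Elvey Price, E. Humbert and K. Raschel, On the finiteness of the group associated with weighted walks in multidimensional orthants, arXiv:2512.24027.
11. G. Fayolle, R. Iasnogorodski and V. Malyshev, *Random Walks in the Quarter-Plane*, Springer, 1999.
12. P. Flajolet, Analytic models and ambiguity of context-free languages, *Theoret. Comput. Sci.* 49 (1987).
13. P. Flajolet and R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
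14. G. B. Folland, *A Course in Abstract Harmonic Analysis*, CRC Press, 1995.
15. W. Fulton and J. Harris, *Representation Theory: A First Course*, Springer, 1991.
16. I. M. Gessel and D. Zeilberger, Random walk in a Weyl chamber, *Proc. Amer. Math. Soc.* 115 (1992).
17. A. J. Guttmann and I. G. Enting, Solvability of some statistical mechanical systems, *Phys. Rev. Lett.* 76 (1996).
18. D. Ioffe, Ornstein–Zernike behaviour and analyticity of shapes for self-avoiding walks on $\mathbb Z^d$, *Markov Process. Related Fields* 4 (1998).
19. N. Madras and G. Slade, *The Self-Avoiding Walk*, Birkhäuser, 1993.
20. H. Kesten, On the number of self-avoiding walks, *J. Math. Phys.* 4 (1963).
21. I. Kurkova and K. Raschel, On the functions counting walks with small steps in the quarter plane, *Publ. Math. IHÉS* 116 (2012).
22. S. Melczer and M. Mishna, Singularity analysis via the iterated kernel method, *Combin. Probab. Comput.* 23 (2014).
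23. M. Mishna and A. Rechnitzer, Two non-holonomic lattice walks in the quarter plane, *Theoret. Comput. Sci.* 410 (2009).
24. A. Rechnitzer, Haruspicy 2: the anisotropic generating function of self-avoiding polygons is not D-finite, *J. Combin. Theory Ser. A* 113 (2006).
25. M. Reed and B. Simon, *Methods of Modern Mathematical Physics I: Functional Analysis*, Academic Press, 1980.
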